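\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\F{\mathcal F}
\def\ep{\varepsilon}
\renewcommand{\bar}{\overline}

\begin{document}

\title[Correctors and limit shapes in the plane]{Existence and uniqueness of correctors for random Hamilton-Jacobi equations in the plane, and the differentiability of limit shapes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}

\noindent We study convex first-order Hamilton-Jacobi equations in planar random media with a finite range of dependence. For a class that includes the mechanical and eikonal Hamiltonians, we prove that the sublevel sets of the effective Hamiltonian are strictly convex above its minimum. We deduce that, for every slope outside the flat spot, a corrector exists, is unique up to constants and has stationary increments. The same argument shows that the limit shape of planar first passage percolation is differentiable for all nonconstant i.i.d.\ weights with finite mean and positive time constant. In every dimension $d\geq2$ the limit shape has no vertex and, hence, is not a polytope.

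\section*{R\'esum\'e}

\noindent Nous \'etudions des \'equations de Hamilton-Jacobi convexes du premier ordre dans un milieu al\'eatoire plan \`a port\'ee de d\'ependance finie. Pour une classe contenant les hamiltoniens m\'ecaniques et eikonaux, les sous-niveaux du hamiltonien effectif sont strictement convexes au-dessus de son minimum. \`A toute pente hors de la partie plate correspond un correcteur, unique \`a une constante pr\`es et \`a accroissements stationnaires. Le m\^eme argument \'etablit la diff\'erentiabilit\'e de la forme limite en percolation de premier passage plane, et l'absence de sommets en toute dimension.

\section{Introduction}

This paper is about the correctors of the Hamilton-Jacobi equation
\begin{equation}\label{eq:HJ}
u^\ep_t+H\Big(Du^\ep,\frac x\ep,\omega\Big)=0\quad\text{in }\ \R^d\times(0,\infty),
\end{equation}
where $H=H(p,x,\omega)$ is a stationary random field, convex and coercive in $p$. By the work of Souganidis \cite{S} and Rezakhanlou and Tarver \cite{RT}, in an ergodic medium the solutions converge as $\ep\to0$ to those of $u_t+\bar H(Du)=0$, with $\bar H$ deterministic, convex and coercive.
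\smallskip

A \emph{corrector} for the slope $p\in\R^d$ is a viscosity solution of
\begin{equation}\label{eq:cor}
H(p+D\chi,x,\omega)=\bar H(p)\quad\text{in }\ \R^d,\qquad \lim_{|x|\to\infty}\frac{\chi(x)}{|x|}=0 .
\end{equation}
In periodic media every slope has one (Lions, Papanicolaou and Varadhan \cite{LPV}). In random media Lions and Souganidis \cite{LS} found that correctors may fail to exist on the \emph{flat spot}, the set where $\bar H$ is minimal. Outside the flat spot they exist when $d=1$; see \cite{LS} and Davini and Siconolfi \cite{DS1}. The difficulties that arise when $d\geq2$ are discussed in \cite{DS2}.
\smallskip

Our starting point is the theorem of Cardaliaguet and Souganidis \cite{CS}, which also covers viscous and nonconvex equations and builds on ideas of Damron and Hanson \cite{DH1}. For \eqref{eq:HJ} it gives a corrector whenever $p$ is an extreme point of $\{\bar H\leq\bar H(p)\}$. It leaves two questions. Which slopes are extreme? And can the corrector be chosen as a function of $\omega$ with stationary increments? The second is raised explicitly in \cite{CS}.
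\smallskip

Ergodicity alone cannot settle the first question. In periodic planar media the level sets of $\bar H$ typically contain segments (Mather \cite{Ma}, Bangert \cite{Ba}). By duality, such a segment is a corner of the limit shape of the associated random metric, and H\"aggstr\"om and Meester \cite{HM} realized every symmetric convex body as the limit shape of an ergodic model. Independence is expected to remove the corners. For first passage percolation this is a long-standing conjecture, and so is the weaker claim that the limit shape is not a polytope; see Auffinger, Damron and Hanson \cite{ADH}. Nonpolygonal shapes were obtained for weights with a large atom at the bottom of their support by Damron and Hochman \cite{DHo} and by Auffinger and Damron \cite{AD}, who proved differentiability at the edge of the percolation cone. Bakhtin and Dow \cite{BD} proved differentiability for continuous models, built on Poisson processes, whose law behaves well under linear changes of variables. We know of no earlier result for general weights or for general media with finite range of dependence.
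\smallskip

We answer both questions in the plane, assuming a finite range of dependence and no symmetry or smoothness of the law. For Hamiltonians such as $|p|^2-V(x,\omega)$ and $a(x,\omega)|p|$, \emph{every} slope outside the flat spot is extreme. Its corrector is unique up to constants and has stationary increments. The proof also gives the differentiability of the limit shape in planar first passage percolation, and shows in all dimensions that this shape is not a polytope.
\smallskip

The idea is as follows. Suppose that the limit shape has a corner in the direction $e$, and consider tubes parallel to $e$ of large width $\ell$. A path that starts at a prescribed place is unlikely to beat the asymptotic cost by a fixed fraction of $\ell$ inside such a tube, however long it is. Otherwise one could drift sideways through independent tubes, collect these gains and beat the shape theorem. Next suppose that such shortcuts, starting anywhere, are rare in tubes of length $s$. The corner makes lateral moves expensive, so that long geodesics run straight, and a tube of length $s$ can be traversed at almost no loss with probability bounded below. A shortcut can then be reached from a prescribed place, and so shortcuts are even rarer than supposed. This lets us double $s$ indefinitely \emph{with $\ell$ fixed}. Hence there are no shortcuts at all, which is too rigid for the media we consider.
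\smallskip

The coarse graining of geodesics is in the tradition of Kesten \cite{K} and Alexander \cite{Al}. The last step for Hamilton-Jacobi equations is related to the link between differentiability and foliations in \cite{Ma,Ba}. The uniqueness proof combines the stationary solutions of \cite{DH1,CS} with the path crossing trick of Alm and Wierman \cite{AW}, in the spirit of Damron and Hanson \cite{DH2}. For related uniqueness results on lattice Busemann functions see Ahlberg and Hoffman \cite{AH} and Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS}.

\section{The assumptions and the main results}

Let $d\geq2$. We take $\Omega=C(\R^d\times\R^d)$ with the topology of locally uniform convergence and write $H(p,x,\omega)=\omega(p,x)$. Translations act by $H(p,x,\tau_z\omega)=H(p,x+z,\omega)$. Given a Borel probability measure $\P$ on $\Omega$, let $\F(U)$ be the $\sigma$-field generated by the $H(p,x,\cdot)$ with $p\in\R^d$ and $x\in U$. All $\sigma$-fields are completed, so that events defined by the existence of a path or a solution, which are projections of Borel sets, are measurable. Balls $B_r(z)$ are closed and $B_r=B_r(0)$.
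\smallskip

{\bf Assumption $({\bf H})$:}
\begin{itemize}
\item[(i)] $\P$ is invariant under $\tau_z$ for all $z\in\R^d$, and $\F(U)$ and $\F(V)$ are independent whenever $\operatorname{dist}(U,V)\geq1$.
\item[(ii)] $H$ is convex in $p$, is bounded and uniformly continuous on each $B_R\times\R^d$, and $\inf_xH(p,x,\omega)\to\infty$ as $|p|\to\infty$, all uniformly for $\omega$ in a set of full probability.
\item[(iii)] Almost surely, $\{p:H(p,x,\omega)\leq\mu\}$ is strictly convex for all $x$ and all $\mu>\mu_0:=\operatorname{ess\,sup}H(0,0,\cdot)$.
\end{itemize}

Let $v^{\delta,p}$ be the bounded solution of $\delta v+H(p+Dv,x,\omega)=0$ in $\R^d$. It is stationary and Lipschitz continuous uniformly in $\delta$, and $-\delta v^{\delta,p}(0,\cdot)\to\bar H(p)$ almost surely \cite{S,RT,AS}.

\begin{thm}\label{thm:cor}
Assume $({\bf H})$ with $d=2$, and let $\bar H(p)>\mu_0$. For $\P$-a.e.\ $\omega$, problem \eqref{eq:cor} has exactly one solution $\chi(\cdot,\omega)$ with $\chi(0,\omega)=0$. It is measurable in $\omega$ and has stationary increments, that is,
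$$\chi(x+z,\omega)-\chi(z,\omega)=\chi(x,\tau_z\omega)\quad\text{for all }x,z\in\R^2.$$
Moreover, $v^{\delta,p}-v^{\delta,p}(0,\cdot)\to\chi$ locally uniformly, in probability, as $\delta\to0$.
\end{thm}

The main step is geometric. A \emph{facet} of a convex body in $\R^d$ is a face of dimension $d-1$.

\begin{thm}\label{thm:facet}
Assume $({\bf H})$ and let $\mu>\mu_0$. Then $\{\bar H\leq\mu\}$ has no facet. In particular, it is strictly convex when $d=2$.
\end{thm}

In first passage percolation the edges of $\Z^d$ carry i.i.d.\ nonnegative weights, and $m(y,z)$ is the least total weight of a path from $y$ to $z$. Suppose that the weights have finite mean and vanish with probability less than the bond percolation threshold $p_c(d)$. Then there is a norm $\bar m$ such that $m(0,z)=\bar m(z)+o(|z|)$ almost surely \cite{CD,K}. Its unit ball is the \emph{limit shape}. A \emph{vertex} is a boundary point whose normal cone has nonempty interior.

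\begin{thm}\label{thm:fpp}
If, in addition, the weights are not almost surely constant, then the limit shape has no vertex and, hence, is not a polytope. When $d=2$, its boundary is a $C^1$ curve.
\end{thm}

We add a few comments.
\smallskip

If $H(p,x,\omega)\geq H(0,x,\omega)$, as is the case when $H$ is even in $p$, then $\mu_0=\min\bar H$; see \cite{ACS}. Theorem \ref{thm:cor} then covers all slopes outside the flat spot. Uniqueness holds among all sublinear solutions, stationary or not. The exceptional null set may depend on $p$.
\smallskip

Theorem \ref{thm:facet} fails without (iii), as $H=|p|_\infty$ shows. It also fails if $\P$ is only invariant under $\Z^d$, since periodic media are then allowed.
\smallskip

Theorem \ref{thm:fpp} verifies hypotheses on the limit shape made in several works. Examples are the differentiability assumed in \cite{DH2} to exclude bigeodesics in a fixed direction, and the lower bound on the number of extreme points assumed by Dembin, Elboim and Peled \cite{DEP}.
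\smallskip

We do not treat viscous equations. When $d\geq3$ we do not exclude faces of dimension between $1$ and $d-2$.

\section{The proof of Theorems \ref{thm:facet} and \ref{thm:fpp}}

We handle two models at once. In the \emph{lattice model} of Theorem \ref{thm:fpp}, the sites are the points of $\Z^d$, paths are nearest neighbor paths, and the cost $T(\gamma)$ is the sum of the weights along $\gamma$. In the \emph{continuous model} we fix $\mu>\mu_0$. All points of $\R^d$ are sites, paths are Lipschitz curves, and
$$T(\gamma)=\int\sigma(\gamma,\dot\gamma),\qquad\sigma(x,v)=\max\{p\cdot v:H(p,x,\omega)\leq\mu\}.$$
Here $\sigma$ is continuous and $\lambda|v|\leq\sigma(x,v)\leq\Lambda|v|$ with deterministic $\lambda,\Lambda>0$. The cost is lower semicontinuous and minimizing paths exist.
\smallskip

In both models $m(y,z)$ is the infimum of the costs of paths from $y$ to $z$. There is a compact convex set $K$, with $0$ in its interior and support function $\bar m$, such that almost surely
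\begin{equation}\label{eq:shape}
m(0,z)=\bar m(z)+o(|z|)\quad\text{and}\quad m(-z,0)=\bar m(z)+o(|z|).
\end{equation}
In the continuous model $K=\{\bar H\leq\mu\}$; see \cite{AS}. Facets of $K$ correspond to vertices of $\{\bar m\leq1\}$, so both theorems say that $K$ has no facet. They will follow from the next result.

\begin{prop}\label{prop:rigid}
Suppose that $F=\{q\in K:q\cdot e=1\}$, where $\bar m(e)=1$, is a facet of $K$, and let $q_0$ be in its relative interior. There is a deterministic $C$ such that, almost surely,
\begin{equation}\label{eq:rigid}
m(y,z)\geq q_0\cdot(z-y)-C\quad\text{for all sites }y,z.
\end{equation}
In the continuous model we also have $\P[m(0,ne)\leq n+C]\geq1/C$ for all large $n$.
\end{prop}

We fix $F$, $e$ and $q_0$ until the proposition is proved. Constants $C,c>0$ depend only on them and on the model. We use the linear coordinates $t(z)=q_0\cdot z$ and $z^\perp$, the orthogonal projection of $z$ on $e^\perp\simeq\R^{d-1}$. The displacement of a path is denoted by $\Delta\gamma$. Its \emph{width} is the maximum of $|(y-y_0)^\perp|$ over its points $y$, where $y_0$ is its starting point.
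\smallskip

Let $q_1,\dots,q_{2d-2}$ be the endpoints of the chords of $F$ through $q_0$ in the directions of a basis of $e^\perp$. The \emph{gains} of a path are
$$g_j(\gamma)=q_j\cdot\Delta\gamma-T(\gamma)\quad(0\leq j\leq2d-2),\qquad g^*=\max_{j\geq1}g_j .$$
Each $g_j$ is additive under concatenation. There are $\theta_j>0$ with sum $1$ and $\kappa\in(0,1]$ such that
\begin{equation}\label{eq:corner}
g_0=\sum_{j\geq1}\theta_jg_j\qquad\text{and}\qquad g_0(\gamma)\leq g^*(\gamma)-8\kappa|(\Delta\gamma)^\perp| .
\end{equation}
This inequality is where we use that $F$ has dimension $d-1$.
\smallskip

We record two elementary tools.
\smallskip

{\it Joining.} For $z\in\Z^d$, let $\mathcal J_r(z)$ be the event that every site of $B_r(z)$ can be joined to $z$, in both directions, by paths in $B_{Cr}(z)$ of cost at most $Cr$. If $C$ is large enough, \eqref{eq:shape} gives $\P[\mathcal J_r(z)]\to1$ as $r\to\infty$.
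\smallskip

{\it Selection.} Fix $j\geq1$ and a signed coordinate vector $a$ with $q_j\cdot a>0$. Consider a random family of paths, in which membership of a path depends only on the path and its cost. Suppose that their endpoints lie in a fixed bounded set and that, along each of them, $q_j\cdot y$ is maximal at the endpoint. List the possible integer parts $z$ of the endpoints by increasing $q_j\cdot z$, breaking ties deterministically. Let $E_z$ be the event that $z$ is the first one realized by a path of the family. The $E_z$ partition the event that the family is nonempty, and
\begin{itemize}
\item[(S1)] $E_z$ is independent of the medium in $\{y:q_j\cdot(y-z)\geq C\}$;
\item[(S2)] the cost of the segment $[z,z+na]$ is at most $\Lambda n$ in the continuous model, and is a sum of $n$ weights independent of $E_z$ in the lattice model.
\end{itemize}
The same applies to the starting points of paths along which $q_j\cdot y$ is minimal at the start. One lists them by decreasing $q_j\cdot z$, and uses the half-space $\{q_j\cdot(y-z)\leq-C\}$ and the segment $[z-na,z]$.
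\smallskip

The first lemma concerns paths that start near a prescribed point. It puts no restriction on their length.

\begin{lem}\label{lem:start}
Let $\alpha_\ell(A,\eta)$ be the supremum over $z\in\R^d$ of the probability that some path of width at most $A\ell$ starts in $B_{A\ell}(z)$ and has $g^*\geq\eta\ell$. Then $\alpha_\ell(A,\eta)\to0$ as $\ell\to\infty$, for all $A,\eta>0$.
\end{lem}

\begin{proof}
Cover $B_{A\ell}(z)$ by a bounded number of balls of radius $c\eta\ell$ with integer centers, and use the joining events. After renaming $\ell$ and $\eta$, it suffices to show that, for fixed $j\geq1$, the probability that some path from $0$ of width at most $\ell$ has $g_j\geq\eta\ell$ tends to $0$.

Write $q=q_j$. Since $T\geq0$, stopping a path at a maximum point of $q\cdot y$ does not decrease $g_j$. So it is enough to bound, uniformly in $L$, the probability of the event $E$ that there is such a path which ends in $B_L$ and along which $q\cdot y$ is maximal at the end. Set $\zeta=z$ on the selection event $E_z$, and $\zeta=0$ off $E$. Then $\zeta$ is bounded and depends only on the medium in $\{|y^\perp|\leq\ell\}$.
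\smallskip

{\it Step 1: drifting sideways.} As $q$ is on the relative boundary of $F$, there is a unit vector $w\perp e$ with $q\cdot w=\max_{q'\in F}q'\cdot w$. This maximum is the directional derivative of $\bar m$ at $e$ along $w$. Hence
$$\bar m(Ne+w)-q\cdot(Ne+w)\to0\quad\text{as }N\to\infty.$$
Fix $\rho>0$. For $y,v\in\Z^d$, let $\xi(y)$ be the least cost of a path from $y$ to $y+v$ inside $B_R(y)$, minus $q\cdot v$. Taking $N$ large, then for $v$ a large multiple of a rational vector close to $Ne+w$, and then $R$ large, we obtain
$$w\cdot v>0,\qquad q\cdot v>0,\qquad\E[\xi(0)]\leq\rho\,w\cdot v .$$
Fix also $n$ so large that the balls $B_R(z+na+iv)$, $i\geq0$, lie in the half-space of (S1). None of $v,R,n$ depends on $\ell$ or $L$.

Let $k=\lceil6\ell/(w\cdot v)\rceil$ and $\Xi(y)=\sum_{i=0}^{k-1}\xi(y+iv)$. The ergodic theorem gives $\E[\Xi(0)^+]\leq6\rho\ell+o(\ell)$. For large $\ell$, concatenation yields a path from $0$ to $\zeta'=\zeta+na+kv$ which stays in $\{w\cdot y\geq-2\ell\}$ and has
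$$g_j\geq G:=(\eta\ell-C)\mathbf 1_E-T([\zeta,\zeta+na])-\Xi(\zeta+na).$$
Using (S1) and (S2) on each $E_z$, and the unconditional bounds off $E$, we find
\begin{equation}\label{eq:EG}
\E[G]\geq\eta\ell\,\P[E]-12\rho\ell-o(\ell),
\end{equation}
where $o(\ell)$ is uniform in $L$.
\smallskip

{\it Step 2: $\E[G]\leq0$.} Fix $\theta\in(0,1)$. For $z\in\Z^d$, let $\phi(z)\geq0$ be the supremum of $\theta q\cdot\Delta\gamma-T(\gamma)$ over the paths from $z$ that stay in $\{w\cdot(y-z)\geq-2\ell\}$. It is almost surely finite by \eqref{eq:shape}, since $q\in K$.

For large $\ell$ and every possible value $z$ of $\zeta'$, this half-space lies in $\{w\cdot y\geq2\ell\}$, where the medium is independent of $\zeta'$. Thus $\phi(\zeta')$ has the same law as $\phi(0)$. Concatenation gives
$$\phi(0)\geq G'+\phi(\zeta'),\qquad G':=G-(1-\theta)q\cdot\zeta'.$$
Therefore $\E[\min(G'+\phi(\zeta'),M)-\min(\phi(\zeta'),M)]\leq0$ for every $M$. The integrand is dominated by the integrable variable $|G'|$ and tends to $G'$ as $M\to\infty$. So $\E[G']\leq0$, and we let $\theta\to1$.
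\smallskip

By \eqref{eq:EG}, $\P[E]\leq12\rho/\eta+o(1)$, and $\rho$ is arbitrary.
\end{proof}

For $j\geq1$, a \emph{$j$-shortcut} is a path of width at most $4\ell$, with $g_j\geq\kappa\ell$, along which $q_j\cdot y$ is minimal at the start. A \emph{shortcut} is a $j$-shortcut for some $j$. Discarding the part of a path before a minimum point of $q_j\cdot y$, we see that
\begin{equation}\label{eq:trim}
\text{a path of width at most $2\ell$ with $g^*\geq\kappa\ell$ contains a shortcut.}
\end{equation}
Let $Q_s=\{y:0\leq t(y)\leq s,\ |y^\perp|\leq\ell\}$ and
$$\beta(s)=\sup_{z\in\R^d}\P[\text{some shortcut starts in }z+Q_s].$$
This function, which also depends on $\ell$, is nondecreasing and satisfies $\beta(2s)\leq2\beta(s)$.
\smallskip

Now let $s\geq2\ell$ and $0<\eta\leq\kappa$. The \emph{layers} are the sets $\mathcal L_i=\{is\leq t\leq is+\ell\}$, $i\in\Z$. A \emph{passage} is a path from some $\mathcal L_i$ to $\mathcal L_{i+1}$ with $g_0\geq-\eta\ell$. Shortcuts and passages are called \emph{special}. We divide $\R^d$ into \emph{blocks}, indexed by the integer part of $(t(y)/s,y^\perp/\ell)$. The enlargement $D^*$ of a block $D$ is the union of the $9^d$ blocks whose indices differ from that of $D$ by at most $4$ in each coordinate.

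\begin{lem}\label{lem:special}
For each $\eta\in(0,\kappa]$ there is $\pi_0>0$ such that, for all large $\ell$ and all $s\geq2\ell$, some enlarged block contains a special path with probability at least $\pi_0$.
\end{lem}

\begin{proof}
{\it Step 1: cutting a geodesic.} Let $\Gamma$ be a path from $0$ to the integer part of $ne$ which is minimizing in the continuous model, and self-avoiding and within $1$ of the infimum in the lattice model. By \eqref{eq:shape}, $g_0(\Gamma)=o(n)$ almost surely.

Divide $\Gamma$ into \emph{legs}: a leg that starts in $\mathcal L_i$ ends on first reaching $\mathcal L_{i-1}\cup\mathcal L_{i+1}$. The last leg may be incomplete. Within each leg, make a cut as soon as the piece traveled since the previous cut, or since the start of the leg, has $g^*\geq\kappa\ell$ or $|(\Delta\gamma)^\perp|\geq\ell$. For large $\ell$, every piece has width at most $2\ell$ and $g_0\leq g^*\leq2\kappa\ell$. If a leg is cut at least once, merge its final remainder with the preceding piece. Call the resulting subpaths \emph{arcs}, and let $M$ be their number.

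Each arc has width at most $4\ell$ and $g_0\leq4\kappa\ell$, and $t$ varies by at most $3s$ along it. So it lies in the enlargement of the block where it starts, and $M\geq(n-C)/(3s)$.

An arc other than the last one that contains no special path has $g_0\leq-\eta\ell$. Indeed, if it comes from a leg that was cut, then by \eqref{eq:trim} its first piece has $|(\Delta\gamma)^\perp|\geq\ell$, and \eqref{eq:corner} gives $g_0\leq-4\kappa\ell$ for the arc. Otherwise it is a whole leg. This leg either goes backward, so that $g_0\leq-\ell$, or goes forward and is not a passage.

If $S$ arcs contain a special path, it follows that
$$o(n)=g_0(\Gamma)\leq4\kappa\ell(S+1)-\eta\ell(M-S-1).$$
Hence, almost surely, $S\geq\eta M/6$ for all large $n$.
\smallskip

{\it Step 2: special paths in one block.} Let $N_D$ be the largest number of pairwise \emph{separated} special paths in $D^*$. In the lattice model this means self-avoiding and edge-disjoint. In the continuous model it means that the ranges of $t$ along them are at mutual distance at least $C_*:=|q_0|+1$. We claim that
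\begin{equation}\label{eq:geom}
\P[N_D\geq k]\leq\P[N_D\geq1]^k .
\end{equation}
In the lattice model this is the van den Berg-Kesten inequality for disjoint occurrence under a product measure \cite{BK,AGH}. In the continuous model, let $b$ be the least integer such that $D^*\cap\{t\leq b\}$ contains $k-1$ separated special paths. If $N_D\geq k$, then $D^*\cap\{t\geq b+C_*-1\}$ contains a special path. For each value of $b$ the two regions are independent, and \eqref{eq:geom} follows by induction.

Next, at most $CN_D$ arcs start in $D$ and contain a special path. In the lattice model this is clear. In the continuous model, choose one special path in each such arc. Each has length at least $c\ell$. For any $t_0$, the set $D^*\cap\{|t-t_0|\leq C_*\}$ has diameter at most $C\ell$. Since $\Gamma$ is minimizing, its length between its first and last visits to this set is at most $C\ell$, so at most $C$ of the chosen paths meet the set. The ranges of $t$ along the chosen paths, enlarged by $C_*$, are thus intervals with overlap at most $C$. They can be split into $C$ families of disjoint intervals, which proves the claim.
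\smallskip

{\it Step 3: counting.} The indices of the blocks where the arcs start form one of at most $9^{dM}$ walks from the origin. By Steps 1 and 2, almost surely there are arbitrarily large $M$ for which the set $W$ of blocks visited by one of these walks satisfies
\begin{equation}\label{eq:animal}
\sum_{D\in W}N_D\geq c\eta M .
\end{equation}
Choose $\theta$ with $2\cdot9^de^{-\theta c\eta}<1$. Then choose $\pi_0$ with $\sum_{k\geq0}e^{10^d\theta k}\pi_0^k\leq2$.

If the lemma fails for this $\pi_0$, then \eqref{eq:geom} gives $\E[\exp(10^d\theta N_D)]\leq2$ for every $D$. For large $\ell$, the $N_D$ whose indices are congruent modulo $10$ are independent. H\"older's inequality over the $10^d$ classes yields $\E[\exp(\theta\sum_{D\in W}N_D)]\leq2^M$ for each fixed $W$. So \eqref{eq:animal} holds for some walk with probability at most $(2\cdot9^de^{-\theta c\eta})^M$, and the Borel-Cantelli lemma gives a contradiction.
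\end{proof}

It follows that, as long as shortcuts are rare, one can travel along $e$ to a prescribed point at a small loss.

\begin{lem}\label{lem:wait}
There is $C_0$, and for each $\eta\in(0,\kappa]$ there is $\pi_1\in(0,1)$, such that the following holds for all large $\ell$. Let $s\geq2\ell$ satisfy $\beta(s)\leq\pi_1$, and let $z\in\Z^d$ and $j\geq1$. Then, with probability at least $\pi_1$, there is a path from $B_{C_0\ell}(z-se)$ to $z$ which has width at most $C_0\ell$, lies in $\{q_j\cdot(y-z)\leq C_0\eta\ell\}$ and has $g_j\geq-C_0\eta\ell$.
\end{lem}

\begin{proof}
Let $D^*$ be given by Lemma \ref{lem:special}. It contains a shortcut with probability at most $C\beta(s)$. If $\pi_1$ is small, it therefore contains a passage with probability at least $\pi_0/2$.

The set $D^*$ meets at most $C$ layers, each in a set of diameter at most $C\ell$. Cover these sets by $C\eta^{-d}$ balls $B_{\eta\ell}(z')$ with $z'\in\Z^d$. By Lemma \ref{lem:start}, for $\ell$ large independently of $s$, the following holds outside an event of probability $\pi_0/4$: all the $\mathcal J_{\eta\ell}(z')$ occur, and every path in $D^*$ that starts in a layer has $g^*\leq\eta\ell$.

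In this case let $\gamma$ be a passage in $D^*$, with endpoint $y_1$. The identity in \eqref{eq:corner} gives $g_j(\gamma)\geq-2\eta\ell/\theta_j$. Every initial part of $\gamma$ has $g_j\leq\eta\ell$, so every terminal part has $g_j\geq-C\eta\ell$. As $T\geq0$, this implies $q_j\cdot(y-y_1)\leq C\eta\ell$ for all $y$ on $\gamma$.

Extending $\gamma$ to the center $z'$ of a ball containing $y_1$, we obtain a path with the required properties for $z'$. For one of the centers this happens with probability at least $c\eta^d\pi_0$. We decrease $\pi_1$ if necessary and translate $z'$ to $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
We show that $\eta$ and $\ell$ can be fixed so that, for all $s\geq2\ell$,
\begin{equation}\label{eq:boot}
\beta(s)\leq\pi_1\quad\Longrightarrow\quad\beta(s)\leq\pi_1/2 .
\end{equation}
Assume $\beta(s)\leq\pi_1$ and fix $z_0\in\R^d$ and $j\geq1$. Apply the selection rule to the starting points of the $j$-shortcuts that start in $z_0+Q_s$, and let $E_z$ be the resulting events.

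For each possible $z$, choose $s'\in[2\ell,s]$ with $|z-s'e-z_0|\leq C\ell$. Let $n=\lceil C\eta\ell\rceil$, with $C$ so large that, for large $\ell$, the half-space $\{q_j\cdot(y-z+na)\leq C_0\eta\ell\}$ lies in the one given by (S1). We apply Lemma \ref{lem:wait} with $s'$ and the endpoint $z-na$. By (S1), the path it describes exists with conditional probability at least $\pi_1$ given $E_z$. By (S2) and the law of large numbers, for large $\ell$ the segment $[z-na,z]$ costs at most $Cn$ with conditional probability at least $1-\pi_1/2$.

When both events occur, follow that path, then the segment, then move from $z$ to the start of the shortcut, and finally follow the shortcut. The resulting path starts in $B_{C_1\ell}(z_0)$, has width at most $C_1\ell$ and satisfies $g_j\geq(\kappa-C_1\eta)\ell$, where $C_1\geq1$ does not depend on $\eta$, $\ell$ or $s$.

Fix $\eta=\kappa/(2C_1)$, which also fixes $\pi_1$. Summing over $z$ and $j$, we get
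$$\frac{\pi_1}2\,\beta(s)\leq(2d-2)\,\alpha_\ell(C_1,\kappa/2).$$
By Lemma \ref{lem:start}, we can now fix $\ell$ so large that \eqref{eq:boot} holds for every $s\geq2\ell$, and also $\beta(2\ell)\leq\pi_1$. Since $\beta(2s)\leq2\beta(s)$, induction gives $\beta(s)\leq\pi_1<1$ for all $s$.
\smallskip

It follows that almost surely there is no shortcut. Otherwise, for some $R$, with positive probability a shortcut would start in the unit cube and stay in $B_R$. As $s\to\infty$, the set $Q_s$ contains arbitrarily many distant integer translates of this cube, and independence would force $\beta(s)\to1$.

By \eqref{eq:trim}, all paths of width at most $2\ell$ then have $g^*<\kappa\ell$. Cut an arbitrary path each time the current piece reaches $|(\Delta\gamma)^\perp|\geq\ell$. By \eqref{eq:corner}, each complete piece has $g_0\leq0$, and the remainder has $g_0\leq\kappa\ell$. This proves \eqref{eq:rigid}.

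Finally, Lemma \ref{lem:wait} now applies to every $s\geq2\ell$. In the continuous model we take $s=n$, let $z$ be the integer part of $ne$, and join the ends of the path to $0$ and $ne$ by segments. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fpp}]
Suppose that $K$ has a facet $F$, and let $b$ be the bottom of the support of the weights. With positive probability, the first $n$ edges in any given coordinate direction have total weight at most $bn+1$. So \eqref{eq:rigid} gives $F\subset[-b,b]^d$. This cube is contained in $K$. Hence $b>0$, $F$ lies in a facet of the cube, and the hyperplane of that facet supports $K$. By symmetry, $\bar m(e_1)=b$.

This is impossible for nonconstant weights, by a standard argument. A self-avoiding path from $0$ to $ne_1$ of cost at most $(1+\rho)bn$ has at most $(1+\rho)n$ steps, of which at least $n$ are equal to $e_1$. The number of paths with these two properties is at most $e^{h(\rho)n+o(n)}$, where $h(\rho)\to0$ as $\rho\to0$. The mean weight exceeds $b$, so each of them has cost at most $(1+\rho)bn$ with probability at most $e^{-cn}$, uniformly for small $\rho$. Thus $\bar m(e_1)>b$.

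When $d=2$, the absence of vertices means that the supporting line at each boundary point is unique, and so the boundary is $C^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:facet}]
Suppose that $K$ has a facet $F$, with $e$ as above. Take affinely independent points $p_0,\dots,p_{d-1}$ in its relative interior, write $t(z)=p_0\cdot z$, and set
$$u_i(z)=\inf_y\,\big(p_i\cdot y+m(y,z)\big).$$
By \eqref{eq:rigid}, $u_i(z)-p_i\cdot z$ is bounded and stationary. Also $u_i(z)-u_i(y)\leq m(y,z)$. The Lipschitz map $\Psi=(u_i-u_0)_{1\leq i\leq d-1}$ is the sum of a bounded stationary field and a linear map onto $\R^{d-1}$ with kernel $\R e$.

Define the \emph{defect} of a path $\gamma$ from $y$ to $z$ as $\sum_i\big(T(\gamma)-u_i(z)+u_i(y)\big)$. Each term is nonnegative. The defect is additive, and it bounds the oscillation of each component of $\Psi$ along $\gamma$.
\smallskip

{\it Step 1: paths without defect at every level of $\Psi$.} By Proposition \ref{prop:rigid}, with positive probability $m(0,ne)\leq n+C$ for infinitely many $n$. The corresponding minimizing paths have bounded defects, so a subsequence converges to an infinite path with finite defect. Along it $t\to\infty$ and $\Psi$ has a limit.

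For $b\in\R^{d-1}$, $\rho>0$ and $k\in\Z$, let $E(b,\rho,k)$ be the event that there is a path from $\{t=k-1\}$ to $\{t=k+1\}$, with defect at most $\rho$, on which $|\Psi-b|\leq\rho$. We have shown that, for each $\rho$, there is a rational $b$ such that with positive probability $E(b,\rho,k)$ holds for all large $k$. These events are the translates of $E(b,\rho,0)$ by $ke$, and $\tau_e$ is mixing by (i). The ergodic theorem gives $\P[E(b,\rho,0)]=1$.

Translations parallel to $\{t=0\}$ shift $b$ arbitrarily, so this holds for every $b$. Here we use stationarity under all of $\R^d$. Taking $b$ and $\rho$ rational and using compactness, we conclude that almost surely, for \emph{every} $b\in\R^{d-1}$, there is a path from $\{t=-1\}$ to $\{t=1\}$ with zero defect on which $\Psi=b$.
\smallskip

{\it Step 2: every value of $\Psi$ is critical.} Let $z$ be a point of such a path, with $|t(z)|<1$, at which all the $u_i$ are differentiable. Take later points $z_n\to z$ of the path with $(z_n-z)/|z_n-z|\to\nu$. We have $u_i(z_n)-u_i(z)=m(z,z_n)$. Also $m(z,z+v)=\sigma(z,v)+o(|v|)$, because $\sigma$ is continuous and convex in $v$. Therefore
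$$Du_i(z)\cdot v\leq\sigma(z,v)\quad\text{for all }v,\qquad Du_i(z)\cdot\nu=\sigma(z,\nu).$$
That is, $Du_i(z)$ maximizes $p\cdot\nu$ over $\{H(\cdot,z,\omega)\leq\mu\}$. By (iii) the maximizer is unique, so $D\Psi(z)=0$.

Choose $t_0\in(-1,1)$ such that all the $u_i$ are differentiable at $\mathcal H^{d-1}$-a.e.\ point of $\{t=t_0\}$. The restriction of $\Psi$ to this hyperplane is a Lipschitz map between spaces of dimension $d-1$. By the above, it takes every value either on a fixed null set or at a point where its derivative vanishes. This contradicts the area formula.
\end{proof}

\section{The proof of Theorem \ref{thm:cor}}

Let $d=2$ and $\mu=\bar H(p)>\mu_0$, and keep the notation of the continuous model. Since $\bar H$ is convex and $\bar H(0)\leq\mu_0$, we have $\partial K=\{\bar H=\mu\}$. By Theorem \ref{thm:facet}, $K$ is strictly convex.
\smallskip

A \emph{solution} now means a viscosity solution of $H(Du,x,\omega)=\mu$ in $\R^2$. It has \emph{slope} $q$ if $u(x)=q\cdot x+o(|x|)$. We recall two standard facts; see \cite{FS}. Every solution satisfies $u(z)-u(y)\leq m(y,z)$, and so is $\Lambda$-Lipschitz. From every $z$ there issues a \emph{$u$-ray}, that is, a curve going to infinity whose points $y$ satisfy $u(z)-u(y)=m(y,z)$. Applying both facts at an intersection point, we see that, for two solutions $u$ and $u'$,
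\begin{equation}\label{eq:cross}
\begin{gathered}
\text{if a $u$-ray from $y$ meets a $u'$-ray from $z$,}\\
\text{then}\quad u(y)-u(z)\geq u'(y)-u'(z).
\end{gathered}
\end{equation}

A \emph{stationary solution with mean $q$} is a random pair $(\omega,u)$, on some probability space, with the following properties. The variable $\omega$ has law $\P$, $u$ is a solution for $\omega$ with $u(0)=0$ and $\E[u(z)]=q\cdot z$ for all $z$, and the law of the pair is invariant under the maps $(\omega,u)\mapsto(\tau_z\omega,u(\cdot+z)-u(z))$. The next lemma is the argument of \cite{CS}.

\begin{lem}\label{lem:CS}
Let $q\in\partial K$. The laws of $\big(\omega,\ x\mapsto q\cdot x+v^{\delta,q}(x)-v^{\delta,q}(0)\big)$ are tight, and each limit as $\delta\to0$ is a stationary solution with mean $q$. Every stationary solution with mean $q$ almost surely has slope $q$.
\end{lem}

\begin{proof}
The first statement follows from the uniform Lipschitz bound, the stationarity of $v^{\delta,q}$, the convergence of $-\delta v^{\delta,q}$ to $\mu$ and the stability of viscosity solutions. By the ergodic theorem, a Lipschitz function with stationary gradient has a random slope $\mathbf q$, and here $\E[\mathbf q]=q$; see \cite{CS}. From $u(z)\leq m(0,z)$ and \eqref{eq:shape} we get $\mathbf q\in K$. Since $q$ is an extreme point of $K$, $\mathbf q=q$ almost surely.
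\end{proof}

For $q\in\partial K$, let $N(q)$ be the closed arc of inward unit normals to $K$ at $q$. If $u$ has slope $q$, then \eqref{eq:shape} shows that all limiting directions of a $u$-ray lie in $N(q)$. By strict convexity these arcs are disjoint. For $q$ near $p$ they lie in the half circle $\{\xi:p\cdot\xi<0\}$.

Fix a unit vector $h\perp p$. If $p^\pm\in\partial K$ are close to $p$ and on opposite sides of it, we can label them so that
\begin{equation}\label{eq:order}
-h,\quad N(p^+),\quad N(p),\quad N(p^-),\quad h
\end{equation}
occur in this order on the circle. Let $u^\pm$ be solutions with slopes $p^\pm$. We say that $y$ \emph{precedes} $z$ if $h\cdot(z-y)>0$, the half-line $L_y=y-[0,\infty)h$ meets no $u^\pm$-ray from $z$, and the half-line $R_z=z+[0,\infty)h$ meets no $u^\pm$-ray from $y$.

\begin{lem}\label{lem:order}
If $y$ precedes $z$, then $u^-(z)-u^-(y)\leq u^+(z)-u^+(y)$. For every solution $u$ with slope $p$, $u(z)-u(y)$ lies between these two numbers.
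\end{lem}

\begin{proof}
Two doubly infinite plane curves whose ends alternate at infinity must meet, as one sees by stopping them on a large circle. By \eqref{eq:order}, this applies to the union of $L_y$ with a $u^-$-ray from $y$ and the union of $R_z$ with a $u^+$-ray from $z$. Only the two rays can meet, and \eqref{eq:cross} gives the first claim.

Likewise, the union of $L_y$ with a $u$-ray from $y$ meets the union of a $u^+$-ray and a $u^-$-ray from $z$. The intersection is not on $L_y$. So \eqref{eq:cross} gives $u(y)-u(z)\geq\min_\pm(u^\pm(y)-u^\pm(z))$. Exchanging $y$ with $z$ and $L_y$ with $R_z$ gives the other bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cor}]
Existence follows from Lemma \ref{lem:CS}. To prove uniqueness, take $p_n^\pm\to p$ as in \eqref{eq:order} and stationary solutions $u_n^\pm$ with means $p_n^\pm$. We couple $u_n^+$ and $u_n^-$ to be conditionally independent given $\omega$, so that they are jointly stationary. Call $z$ \emph{$(n,M)$-regular} if
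$$|u_n^\pm(z+sh)-u_n^\pm(z)|\leq\lambda|s|/2\quad\text{for all }|s|\geq M ,$$
and let $r_{n,M}$ be the probability that a given point is not $(n,M)$-regular.
\smallskip

{\it Step 1: most points are regular.} Passing to a subsequence, we may assume that $(\omega,u_n^+)$ and $(\omega,u_n^-)$ converge in law. The limits are stationary solutions with mean $p$, and hence have slope $p$. As $p\cdot h=0$, for each $\rho>0$ there is $L$ such that $\E|u_n^\pm(Lh)|\leq\rho L$ for all large $n$. The maximal ergodic inequality gives, for either sign,
$$\P\big[\,|u_n^\pm(kLh)|>\lambda|k|L/4\ \text{ for some }k\in\Z\,\big]\leq8\rho/\lambda .$$
Interpolating with the Lipschitz bound, we obtain
\begin{equation}\label{eq:tight}
\lim_{M\to\infty}\limsup_{n\to\infty}r_{n,M}=0 .
\end{equation}

{\it Step 2: regular points are ordered.} Let $z$ be regular, $|a|\leq c_0M$ with $c_0=\lambda/(5\Lambda)$, and $|s|\geq M$. Along a $u_n^\pm$-ray, $u_n^\pm$ decreases by at least $\lambda$ times the distance from the initial point. Since
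$$\lambda|s|/2+\Lambda|a|<\lambda(|s|-|a|),$$
no such ray from $z$ contains $z+a+sh$, and no such ray from $z+a$ contains $z+sh$.

Set $z_k=kMh$. It follows that $z_k$ precedes $z_{k'}$ if $k<k'$ and both are regular. Moreover, if $z_{-1},z_0,z_1$ are regular and $y\in B_{c_0M}$, then $z_{-1}$ precedes $y$ and $y$ precedes $z_1$.

By Lemma \ref{lem:order}, $w_n=u_n^+-u_n^-$ is nondecreasing along the regular $z_k$. Let $X_k=w_n(z_{k+1})-w_n(z_k)$ if both points are regular, and $X_k=0$ otherwise. The sequence $(X_k)$ is nonnegative, bounded and stationary. Since $w_n$ has slope $p_n^+-p_n^-$,
$$\sum_{k=0}^{N-1}X_k\leq\max_{0\leq k\leq k'\leq N}\big(w_n(z_{k'})-w_n(z_k)\big)\leq NM|p_n^+-p_n^-|+o(N).$$
Hence $\E[X_0]\leq M|p_n^+-p_n^-|$.
\smallskip

{\it Step 3: uniqueness.} Suppose that $z_{-1},z_0,z_1$ are regular, and let $u,u'$ be any two solutions with slope $p$. For $y\in B_{c_0M}$, Lemma \ref{lem:order} gives
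$$|(u-u')(z_1)-(u-u')(y)|\leq w_n(z_1)-w_n(y)\leq X_{-1}+X_0 .$$
Fix $R,\rho>0$. For $M\geq R/c_0$, the probability that there are two solutions with slope $p$ whose difference oscillates by more than $\rho$ on $B_R$ is therefore at most
$$3r_{n,M}+4M|p_n^+-p_n^-|/\rho .$$
Letting $n\to\infty$ and then $M\to\infty$, and using \eqref{eq:tight}, we see that this probability is zero. So, almost surely, the solution with slope $p$ is unique up to constants.
\smallskip

{\it Step 4: conclusion.} For a stationary solution $(\omega,u)$ with mean $p$, the conditional law of $u$ given $\omega$ is now the Dirac mass at $p\cdot x+\chi(x,\omega)$. Thus $\chi$ is measurable. The set of $\omega$ for which \eqref{eq:cor} has a unique normalized solution is translation invariant, and on it uniqueness gives the stationarity of the increments. Finally, by Lemma \ref{lem:CS}, $(\omega,v^{\delta,p}-v^{\delta,p}(0))$ converges in law to $(\omega,\chi(\cdot,\omega))$. Since $\chi$ is a function of the common first component, the convergence holds in probability.
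\end{proof}

\end{document}
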